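# Global uniqueness for the solid–fluid inverse problem from one boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** An isotropic elastic solid surrounds an unknown inviscid fluid. We prove that the Neumann-to-Dirichlet map on any open piece of the outer boundary, known for a sufficiently long finite time, determines the interface and all five smooth material coefficients. No foliation, convexity or non-trapping condition is needed, and no relation between the solid and fluid speeds is assumed.

## 1. Introduction

### The model

Let $(M,g)$ be a known compact connected smooth Riemannian 3-manifold with nonempty boundary, for example a smooth Euclidean body. A *medium* consists of:

- an open fluid region $\Omega_-\Subset M^\circ$ with smooth boundary $\Gamma$, possibly disconnected or empty, such that the solid $\Omega_+=M^\circ\setminus\overline{\Omega_-}$ is connected;
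- functions $\lambda,\mu,\rho\in C^\infty(\overline{\Omega_+})$ with $\mu>0$, $3\lambda+2\mu>0$, $\rho>0$;
- positive functions $\lambda_-,\rho_-\in C^\infty(\overline{\Omega_-})$, the bulk modulus and density of the fluid.

Let $\varepsilon(u)$ be the symmetrized covariant derivative, $\sigma(u)=\lambda(\operatorname{div}u)g+2\mu\varepsilon(u)$, and $\nu$ the outer normal of $\Omega_+$. The system of [ES], in displacement form and with zero initial data, is
$$
\begin{aligned}
&\rho\,\partial_t^2u=\operatorname{div}\sigma(u)&&\text{in }\Omega_+,\\
&\rho_-\partial_t^2u^-=-\nabla p,\quad p=-\lambda_-\operatorname{div}u^-&&\text{in }\Omega_-,\\
&u\cdot\nu=u^-\cdot\nu,\quad \sigma(u)\nu=-p\nu&&\text{on }\Gamma,\\
&\sigma(u)\nu=f&&\text{on }\partial M.
\end{aligned}\tag{1}
$$
Fix any nonempty open $\Sigma\subset\partial M$. For $f\in C_c^\infty(\Sigma\times(0,T))$ put $\mathcal N^Tf=u|_{\Sigma\times(0,T)}$.

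For $s>0$ let $L=\operatorname{div}\sigma-s\rho$. The Laplace transform of (1) at $\sqrt s$ is
$$
\begin{gathered}
Lu=0\ \text{ in }\Omega_+,\qquad \operatorname{div}(\rho_-^{-1}\nabla p)=s\lambda_-^{-1}p\ \text{ in }\Omega_-,\\
\sigma(u)\nu=-p\nu,\quad \rho_-^{-1}\partial_\nu p=-s\,u\cdot\nu\ \text{ on }\Gamma,\qquad \sigma(u)\nu=f\ \text{ on }\partial M.
\end{gathered}\tag{2}
$$
For $f\in C_c^\infty(\Sigma)$ put $\mathcal N_sf=u|_\Sigma$. Tildes refer to a second medium.

### Previously known results

Eptaminitakis and Stefanov [ES, Theorem 2] take $M$ and $\Omega_-$ diffeomorphic to balls and $\Sigma=\partial M$. They assume strictly convex foliations for the shear, pressure and fluid speeds $c_{\rm s},c_{\rm p},c_{\rm f}$, and $c_{\rm s}<c_{\rm f}$ on $\Gamma$. Building on [SUV], they recover $\Gamma$ and the three speeds, and also $\rho$ if $c_{\rm p}\ne2c_{\rm s}$. They do not recover $\lambda_-$ and $\rho_-$ separately. For a smooth solid, Zhai [Z] removed the condition $c_{\rm p}\neq2c_{\rm s}$, still assuming foliations.

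In 2026 the geometric hypotheses were removed for Euclidean solids *without interfaces and with full boundary data*. OpenAI [O1] and Diao–Durdiev [DD] recovered $\lambda,\mu$ from static data. Diao, Dong, Durdiev and Zhou [DDDZ] recovered $\lambda,\mu,\rho$ from fixed-frequency or finite-time data. These theorems need data on the whole boundary of the solid. They do not apply to (1), where $\Gamma$ is inaccessible and unknown.

### New results

**Theorem A.** *For any two media and any $\Sigma$ there is $T_*<\infty$ with the following property. If $\mathcal N^T=\widetilde{\mathcal N}^T$ for some $T\in[T_*,\infty]$, then*
$$\Omega_-=\widetilde\Omega_-,\qquad(\lambda,\mu,\rho)=(\tilde\lambda,\tilde\mu,\tilde\rho),\qquad(\lambda_-,\rho_-)=(\tilde\lambda_-,\tilde\rho_-).$$

**Theorem B.** *The map $\mathcal N_s$ for one $s>0$ determines $\Omega_-,\lambda,\mu,\rho$. For two distinct values $s>0$ it also determines $\lambda_-,\rho_-$.*

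Theorem A removes the foliation and speed hypotheses of [ES, Theorem 2], recovers all the coefficients, and uses only local data. The case $\Omega_-=\emptyset$ is uniqueness for smooth isotropic elasticity from an arbitrary boundary patch, on an arbitrary background metric. To our knowledge this is also new. Unlike [DDDZ], we do not treat finite regularity or give an explicit observation time.

### Method and credit

We use a strategy from recent work on the scalar Calderón problem by OpenAI [O2] and Chen, Jiang, Liu and Tao [CJLT]. One attaches an exterior cap, continues a mixed Green kernel, and estimates its flux on shrinking spheres by comparing raising and lowering operators on spherical harmonics. That comparison is a Pestov-type identity; see [PSU]. We prove the versions that we need.

There are two new ingredients. Theorem C, an analogue of E. E. Levi's meromorphic extension theorem, applies to arbitrary Laplace-type systems and to poles of any order. It produces a differential operator carrying the solutions of one Lamé system to solutions of the other. Section 4 proves that this operator is the identity. Finite-type systems, which we use there, also occur in [O1, DDDZ].

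## 2. Continuation of bisolutions

A *Laplace-type system* is $\Delta_gI$ plus a first-order operator with smooth real matrix coefficients. Let $P,Q$ be two such systems. A *bisolution* is a matrix function $G(x,y)$ with $PG=QG=0$. Here $P$ acts on $x$ and the first index, and $Q$ acts on $y$ and the second index, so $P$ and $Q$ commute. Since $P+Q$ is of Laplace type, bisolutions are smooth. They have the unique continuation property (UCP), jointly and in each variable.

Let $U$ be a small ball centred at a point $o$. A smooth surface through $o$ divides $U$ into an open side $W$ and a closed side $K=U\setminus W$.

**Theorem C.** *Let $G$ be a bisolution on $\{(x,y)\in U\times U: x\ne y,\ x\in W\text{ or }y\in W\}$. Suppose that for some $m_0$ we have $G=O(d(x,y)^{-m_0})$ locally uniformly near the diagonal of $W\times W$. Then there are a neighbourhood $U'$ of $o$ and an integer $m$ such that:*

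1. *$G$ extends to a bisolution on $U'\times U'$ minus the diagonal;*
2. *for almost every $x\in U'$, $G(x,y)=O(d(x,y)^{-m})$ as $y\to x$.*

The statement is conformally invariant, after multiplying $P,Q$ by a positive function. We may therefore assume that $K$ is strictly convex at $o$. After shrinking $U$, we have $K\subset\{x_3\ge2c|x|^2\}$ in normal coordinates at $o$, for some $c>0$. Then
$$\ell=x_3-c|x|^2\quad\text{is $g$-concave on }U,\qquad \ell\ge c|x|^2\ \text{ on }K.$$

Call $\phi$ a *weight* if $d\phi\ne0$ and, for some metric conformal to $g$,
$$\operatorname{Hess}\phi(\xi,\xi)+\operatorname{Hess}\phi(\nabla\phi,\nabla\phi)>0\qquad\text{when }\xi\perp\nabla\phi,\ |\xi|=|\nabla\phi|.$$
If $d\varrho\neq0$, then $e^{A\varrho}-1$ is locally a weight for large $A$. For a weight on a compact set $\overline X$, Hörmander's Carleman estimate [H, Ch. 28] absorbs first-order terms and gives
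$$\|e^{\tau\phi}v\|_{L^2}\le C\|e^{\tau\phi}Pv\|_{L^2},\qquad v\in C_c^\infty(X),\ \tau\ge\tau_0.\tag{3}$$

**Lemma 1.** *Let $\phi_1,\phi_2$ be weights on the closures of balls $X,Y$, let $\phi=\phi_1(x)+\phi_2(y)$, and let $a<b$. Let $S\subset\{\phi<b\}$ be closed in $X\times Y$, with $S\cap\{\phi\ge a\}$ compact. For every bisolution $G$ on $(X\times Y)\setminus S$ there is a bisolution on $\{\phi>a\}$ that equals $G$ on $\{\phi>b\}$.*

*Proof.* Choose an open set $O\Subset X\times Y$ containing $S\cap\{\phi\ge a\}$. Choose a smooth $\theta$ vanishing near $S$, with
$$\operatorname{supp}(1-\theta)\subset(O\cup\{\phi<a\})\cap\{\phi<b\}.$$
Take $\chi\in C_c^\infty(X\times Y)$ equal to 1 on $O$, and put $f_1=\chi P(\theta G)$, $f_2=\chi Q(\theta G)$. On $\{\phi>a\}$ the factor $\chi$ can be dropped. Hence $e=Qf_1-Pf_2$ is supported in $\{\phi\le a\}$.

Let $\Pi_\tau$ be the orthogonal projection of $L^2(X,e^{2\tau\phi_1})$ onto the closure of $PC_c^\infty(X)$. By (3), $R_\tau=P^{-1}\Pi_\tau$ is uniformly bounded on that space. It satisfies $PR_\tau=\Pi_\tau$, and $R_\tau P=I$ on $C_c^\infty(X)$. These operators commute with $Q$. Thus $v_\tau=R_\tau f_1$ satisfies
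$$Qv_\tau=f_2+R_\tau e,\qquad Q(f_1-Pv_\tau)=(I-\Pi_\tau)e .$$
All these functions are smooth and compactly supported in $y$, with values in $L^2(X)$. Write $\|\cdot\|_\tau=\|e^{\tau\phi}\cdot\|_{L^2}$. Applying (3) in $y$ gives
$$\|v_{\tau+1}-v_\tau\|_\tau+\|f_1-Pv_\tau\|_\tau+\|f_2-Qv_\tau\|_\tau\le Ce^{a\tau}.$$
So along the integers $v_\tau$ converges in $L^2_{\rm loc}(\{\phi>a\})$ to a function $v$ with $Pv=f_1$, $Qv=f_2$. Since $\|v_\tau\|_\tau\le Ce^{b\tau}$, we have $v=0$ on $\{\phi>b\}$. The required bisolution is $\theta G-v$. ∎

**Lemma 2.** *Let $G$ be as in Theorem C, and let $Z\subset U\setminus\{o\}$ be compact. There are a neighbourhood $X_1$ of $Z$, a ball $Y_1$ about $o$, and a bisolution on $X_1\times Y_1$ equal to $G$ for $y\in W$. The same holds with $x,y$ interchanged.*

*Proof.* Local extensions patch by UCP in $y$, so it suffices to treat single points $Z$. The set $O$ of points for which the claim holds is open and contains $W$. Suppose $O\ne U\setminus\{o\}$. Then there is a closed coordinate ball $\overline B\subset U\setminus\{o\}$ with $\overline B\setminus O=\{x_0\}\subset\partial B$.

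On a small ball $X$ about $x_0$ choose a weight $\phi_1$ that is positive inside $B$ and negative outside $\overline B$. Near $o$ take the weight $\phi_2=e^{-A\ell}-1$, which is negative on $K\setminus\{o\}$.

For small $\delta>0$, the compact set $\{x\in\partial X:\phi_1\ge-\delta\}$ lies in $O$. So $G$ extends to $X_1\times Y$, where $X_1$ is a neighbourhood of this set and $Y$ is a small ball about $o$, disjoint from $X$. Put
$$S=(X\setminus X_1)\times(K\cap Y),\qquad\phi=\phi_1+A'\phi_2,\qquad a=-\delta,\qquad b=1+\max\phi_1.$$
Fix $y_1\in Y$ on the negative $x_3$-axis. For large $A'$, the set $S\cap\{\phi\ge a\}$ is compact and $\phi(x_0,y_1)>b$.

Lemma 1 gives a bisolution near $\{x_0\}\times[o,y_1]$ that equals $G$ near $(x_0,y_1)$. By UCP along this segment, it equals $G$ near $(x_0,o)$ for $y\in W$. Thus $x_0\in O$, a contradiction. ∎

**Lemma 3.** *Let $d'$ be the distance of a complete, negatively curved metric on a ball, conformal to $g$. Let $d'(x_0,y_0)=t>0$. A bisolution defined on $\{d'>t\}$ near $(x_0,y_0)$ extends to a neighbourhood of that point.*

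*Proof.* Use normal coordinates $v$ at $x_0$ and $w$ at $y_0$ for this metric. Split them into components perpendicular to the connecting geodesic and components $v_\parallel,w_\parallel$ pointing outward along it. The second variation of length is the index form of a normal Jacobi field. It is positive definite in $(v^\perp,w^\perp)$ because the curvature is negative. So for some $c_1>0$,
$$d'-t\ge v_\parallel+w_\parallel+3c_1(|v^\perp|^2+|w^\perp|^2)+O(|(v,w)|^3).$$
The function $\phi_1=v_\parallel+c_1(2|v^\perp|^2-v_\parallel^2)$ is a weight near $0$. Define $\phi_2(w)$ likewise. On a small product of balls, $S=\{d'\le t\}$ lies in $\{\phi\le-\frac{c_1}2|(v,w)|^2\}$.

Apply Lemma 1 with $a<0<b$ close to 0. A short segment from the origin in the direction $\nabla\phi$ reaches $\{\phi>b\}$ through $\{\phi>0\}$. By UCP, the new bisolution therefore agrees with the old one on $\{d'>t\}$ near the origin. ∎

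### Proof of Theorem C(1)

Let $Y=\{|y|<R\}\Subset U$ with $R$ small. By Lemma 2, $G$ extends to $X\times\{R'<|y|<R\}$ for some $R'<R$ and some ball $X\Subset\{|x|<R'\}$ about $o$. By UCP in $x$, this agrees with the given $G$ also for $y\in W$.

Choose $\delta>0$ with $K\cap\{\ell\le\delta\}\Subset X$, and apply Lemma 2 to $Z=K\cap\{\ell=\delta\}$, with $Y_1\subset X$. Choose $h\in(0,\delta)$ with $K\cap\{\ell\le h\}\subset Y_1$. For $x$ near $Z$, the function $G(x,\cdot)$ is now defined on $Y\setminus(D\cup\{x\})$, where
$$D=\{|y|\le R',\ \ell\ge h\}\supset Z$$
is compact and $g$-convex.

Let $F\ge0$ be smooth, convex, nonincreasing, and positive exactly on $(-\infty,h)$. On $Y$ put
$$g_n=e^{2\psi}g,\qquad\psi=-\log(R^2-|x|^2)+nF(\ell).$$
This metric is complete, and $\operatorname{Hess}_g\psi\ge R^{-2}g$. Its curvature on a plane $\Pi$ is
$$e^{-2\psi}\big(\sec_g\Pi-\operatorname{tr}_\Pi\operatorname{Hess}\psi-|(\nabla\psi)^{\perp\Pi}|^2\big),$$
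which is negative since $R$ is small. Let $d_n$ be its distance. Exteriors of $d_n$-balls are connected.

For $x_0\in X$ let $\beta(x_0)$ be the infimum of all $t>0$ with the following property: for some neighbourhood $X_0$ of $x_0$, there is a bisolution on $X_0\times\{d_n(x_0,\cdot)>t\}$ that equals $G$ for $y$ near $\partial Y$. The function $\beta$ is finite, upper semicontinuous, and zero on $W$. By UCP in $y$, these extensions patch to a bisolution on $\{d_n(x,y)>\beta(x)\}$.

*The function $\beta$ has no positive local maximum.* Suppose it has one at $x_0$, with value $t$. Lemma 3 applies at $(x_0,y_0)$ for every $y_0$ on the sphere $d_n(x_0,\cdot)=t$. In polar coordinates about $x_0$, compactness gives extensions to finitely many sets $X_0\times(t-\epsilon,t+\epsilon)\times O_i$, where the $O_i$ cover $S^2$. For small $X_0$ they all equal the old bisolution at radii above $t+\epsilon/2$. Hence they patch by UCP, and $\beta(x_0)\le t-\epsilon$, a contradiction.

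It follows that $\beta\le\max_Z\beta$ on $X\cap\{\ell\le\delta\}$. Since $g_n=g_0$ on the convex set $D$, we have $\max_Z\beta\le t_0$ with $t_0$ independent of $n$. If $\ell(x)<h$, the $d_n$-ball of radius $t_0$ about $x$ shrinks to $x$ as $n\to\infty$. This gives the extension off the diagonal near $o$. It agrees with the given $G$ for $x\in W$ by UCP in $y$, and then for $y\in W$ by UCP in $x$. ∎

## 3. The singularity has finite order

We now prove Theorem C(2). Shrink $U$ so that $G$ is a bisolution off the diagonal near $\overline U\times\overline U$. An orthonormal frame $e_1,e_2,e_3$ identifies the unit sphere bundle with $U\times S^2$.

### 3.1 A weighted identity

Identify spherical harmonics with homogeneous harmonic polynomials in $z\in\mathbb R^3$. Let $N$ be multiplication by $k$ in degree $k$, and put $H=N+1$. Use the inner product and norms
$$\langle v,w\rangle=\int_{S^2}v\cdot(2N+1)w,\qquad |w|^2=\langle w,w\rangle,\qquad\|w\|^2=\int_U|w|^2dV_g .$$
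The operator $a_j=\partial/\partial z_j$ has adjoint $a_j^*=(2k+1)z_j-|z|^2\partial_{z_j}$ in degree $k$. We sum over repeated indices. Since $a_ja_j=0$, also $a_j^*a_j^*=0$.

Put $M_{ij}=z_i\partial_{z_j}-z_j\partial_{z_i}$, which is skew-adjoint, and $S_{ij}=\frac12(a_i^*a_j+a_j^*a_i)$. In degree $k$, direct computation gives
$$a_i^*a_j=S_{ij}+(k-\tfrac12)M_{ij},\qquad a_ia_j^*=S_{ij}+(2k+1)\delta_{ij}-(k+\tfrac32)M_{ij},\tag{4}$$
as well as $S_{jj}=k(2k-1)$ and $-\sum_{i<j}M_{ij}^2=k(k+1)$.

Let $\nabla_j$ be the Levi-Civita horizontal derivative along $e_j$. The tensors $a,a^*,M,S$ are parallel, and all contractions below are covariant. For a function $\psi(x)$ put $A_j^\pm=\nabla_j\pm\psi_jH$.

**Lemma 4.** *If $\operatorname{Hess}\psi\ge\Lambda g$ and $w$ has degree $k$ and compact support in $U$, then*
$$\|a_j^*A_j^-w\|^2-\|a_jA_j^+w\|^2\ge(2\Lambda-C)(k+1)^3\|w\|^2+(2k+1)\int\big(|\nabla w|-(k+1)|\nabla\psi||w|\big)^2,$$
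*where $C$ depends only on $g$.*

*Proof.* Put $\alpha=k+1$. Expand both squares using (4), and integrate the symmetric cross terms by parts. The left side equals
$$
\begin{aligned}
&(2k+1)\int\big(|\nabla w|^2+\alpha^2|\nabla\psi|^2|w|^2\big)+4\alpha\int\langle M_{ij}\nabla_jw,\psi_iw\rangle\\
&\quad+\alpha\int\psi_{ij}\big\langle(2S_{ij}+(2k+1)\delta_{ij})w,w\big\rangle-(2k+1)\int\langle M_{ij}\nabla_jw,\nabla_iw\rangle .
\end{aligned}
$$
We have $|\langle M_{ij}\nabla_jw,\psi_iw\rangle|\le\sqrt{k(k+1)}\,|\nabla\psi||\nabla w||w|$ and $2\sqrt{k(k+1)}\le2k+1$. So the first line dominates the stated square.

Diagonalizing $\psi_{ij}$ shows that the third term is at least $\alpha\Lambda(4k^2+4k+3)\|w\|^2\ge2\Lambda\alpha^3\|w\|^2$. The last integral equals $-\frac12\int\langle M_{ij}[\nabla_i,\nabla_j]w,w\rangle$. This is $O(k^2)\|w\|^2$, because curvature acts by infinitesimal rotations. ∎

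### 3.2 The equation on moving spheres

Put $r=e^{-\psi}$ and $\Theta=1+\sum_{j=1}^6|\nabla^j\psi|$. We assume
$$\operatorname{Hess}\psi\ge\Lambda g,\qquad r\,\Theta^J\le\epsilon_0,\tag{5}$$
with $J\ge2$ large and $\epsilon_0$ small. In §§3.2–3.3 the constants do not depend on $\psi$ or $\Lambda$.

If $u$ solves the transposed system $Q^tu=0$ near $x$, define
$$\mathcal Tu(x)=\int G(x,y)\,Q^t(\chi u)(y)\,dV(y),$$
where $\chi$ is a cutoff equal to 1 near $x$. This does not depend on $\chi$, and $P\mathcal Tu=0$.

For solutions defined near the closed ball $\overline B(x,r(x))$, put $u_x(\omega)=u(\exp_x(r(x)\omega))$. Rescale this ball to unit size. The metric becomes $\delta_{ij}+O(r^2)$, and the lower-order coefficients of $Q^t$ become $O(r)$. So the Dirichlet problem is uniquely solvable. Its Dirichlet-to-Neumann map is a pseudodifferential operator [Tay, Ch. 7], smooth in $(x,r)$ up to $r=0$. Comparing it with the map of the rescaled scalar Laplacian, which has the same principal symbol, we can write it as
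$$N+r^2\Xi_1+r\Xi_0 .\tag{6}$$
Here $\Xi_1$ is scalar of order 1, $\Xi_0$ is a matrix of order 0, and both are smooth in $(x,r)$. Green's formula and (6) give
$$\mathcal Tu(x)=\langle u_x,b(x)\rangle$$
componentwise. The function $b$ is smooth on $U\times S^2$. It is obtained from the Cauchy data of $G(x,\cdot)$ on $\partial B(x,r(x))$ by applying the transpose of (6), smooth multipliers and $(2N+1)^{-1}$.

The horizontal derivative of $u(\exp_xz)$ along $e_j$ is $(\partial_{z_j}+O(|z|^2)\cdot\partial_z)[u(\exp_xz)]$, by the Jacobi equation. By (6), the $i$-th derivative of the rescaled solution on the unit sphere is $(a_i+\omega_i(r^2\Xi_1+r\Xi_0))u_x$. Since $\nabla_jr=-\psi_jr$, we obtain
$$\nabla_ju_x=(r^{-1}a_j-\psi_jN+rV_j+Z_j)u_x .$$
Here $V_j$ is scalar of order 1, $Z_j$ has order 0, and both depend smoothly on $(x,r,r\nabla\psi)$. By (5), they and their first $x$-derivatives are bounded families. Consequently
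$$e_j\langle u_x,b\rangle=\langle u_x,\mathcal D_jb\rangle,\qquad\mathcal D_j=\nabla_j+r^{-1}a_j^*-\psi_jN+rV_j^*+Z_j^* .$$

The traces $u_x$ are dense: solve the Dirichlet problem on a slightly larger ball and let its radius decrease to $r(x)$. Hence $P\mathcal Tu=0$ gives
$$\mathcal D_j\mathcal D_jb+B_j(x)\mathcal D_jb+B_0(x)b=0,$$
where $B_j,B_0$ are the lower-order coefficients of $P$. Substitute $b=rw$, and move all terms containing $Z_j^*$, $B_j$ or $B_0$ to the right. This yields, pointwise in $x$,
$$|\mathcal Lw|\le C(|Hw|+r|\nabla w|),\qquad\mathcal L=r\sum_j(A_j^-+r^{-1}a_j^*+rV_j^*)^2.\tag{7}$$
Since $[H,a_j^*]=a_j^*$, the operator $A_j^-$ commutes with $r^{-1}a_j^*$. Together with $a_j^*a_j^*=0$, this gives
$$\mathcal L=2a_j^*A_j^-+r\mathcal Y,\qquad\mathcal Y=\sum_j\big((A_j^-+rV_j^*)^2+a_j^*V_j^*+V_j^*a_j^*\big).$$

### 3.3 Coercivity

**Lemma 5.** *There are $J,\epsilon_0,\Lambda_0,c>0$ such that (5) with $\Lambda\ge\Lambda_0$ implies*
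$$\|\mathcal Lw\|^2\ge c\big(\Lambda\|Hw\|^2+\|\Theta^{-1}\nabla w\|^2\big),\qquad w\in C_c^\infty(U\times S^2).$$

*Proof.* Put $v=w/r$, $\mathcal X=a_j^*A_j^-\circ r$ and $\mathcal P=\mathcal L\circ r=2\mathcal X+r\mathcal Yr$. Then
$$\|\mathcal Lw\|^2\ge\|\mathcal Pv\|^2-\|\mathcal P^*v\|^2=4\big(\|\mathcal Xv\|^2-\|\mathcal X^*v\|^2\big)+\int\langle\mathcal Rw,w\rangle,$$
where $\mathcal R=r^{-1}([\mathcal P^*,\mathcal P]-4[\mathcal X^*,\mathcal X])r^{-1}$.

We have $\mathcal Xv=a_j^*A_j^-w$. Since $(H+1)a_j=a_jH$, we also have $\mathcal X^*v=-a_jA_j^+w$. Sum Lemma 4 over $k$, using in degree $k$ that
$$\Theta^{-2}|\nabla w|^2\le2\big(|\nabla w|-(k+1)|\nabla\psi||w|\big)^2+2(k+1)^2|w|^2 .$$
For large $\Lambda$ this gives
$$\|\mathcal Xv\|^2-\|\mathcal X^*v\|^2\ge c\int\big(\Lambda|H^{3/2}w|^2+\Theta^{-2}|H^{1/2}\nabla w|^2\big).\tag{8}$$

It remains to bound $\mathcal R$. Say that $\sum_\gamma\Psi_\gamma(x)\partial_x^\gamma$ has *total order* $m$ if each $\Psi_\gamma(x)$ is a scalar pseudodifferential operator on $S^2$ of order $m-|\gamma|$. Since the coefficients are scalar, a commutator of total orders $m$ and $m'$ has total order $m+m'-1$.

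Both $a_j^*A_j^-$ and $\mathcal Y$ have total order 2. The operator $\mathcal X$ contains at most one $x$-derivative. The operator $r\mathcal Yr$ and its adjoint both equal $r^2g^{ij}(x)\partial_{x_i}\partial_{x_j}$ plus terms with at most one $x$-derivative. Thus the terms with three or four $x$-derivatives cancel in the commutators, and
$$\mathcal R=r\sum_{|\gamma|\le2}\Psi_\gamma(x)\partial_x^\gamma,\qquad\operatorname{ord}\Psi_\gamma\le3-|\gamma| .$$
Differentiating a power of $r$ reproduces that power, multiplied by derivatives of $\psi$. So the seminorms of $\Psi_\gamma$ and $\partial_x\Psi_\gamma$ are $O(\Theta^{J'})$ for a fixed $J'$. Integrating by parts once in the terms with $|\gamma|=2$, we get
$$\Big|\int\langle\mathcal Rw,w\rangle\Big|\le C\int r\Theta^{J'}\big(|H^{3/2}w|^2+|H^{1/2}\nabla w|^2\big).$$
With $J=J'+2$ and $\epsilon_0$ small, (8) absorbs this term. ∎

### 3.4 Proof of Theorem C(2)

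Fix $\Lambda$ so large and $\epsilon_0$ so small that Lemma 5 absorbs the right side of (7). Choose $h>0$ with $K\cap\{\ell\le2h\}\Subset U$, and $\chi\in C_c^\infty(U)$ equal to 1 near this set.

Let $F:\mathbb R\to(0,\infty)$ be smooth, convex and decreasing, affine on $(-\infty,0]$, and equal to $1/t$ for $t\ge1$. Put
$$F_n(t)=\sqrt n\,F(\sqrt n\,t),\qquad\psi^{(n)}=A+\Lambda|x|^2+F_n(\ell-h),\qquad r_n=e^{-\psi^{(n)}}.$$
We have $|F_n^{(j)}|\le C_jF_n^{j+1}$ uniformly in $n$. Hence $\Theta\le C_\Lambda(1+F_n)^7$, while $r_n\le e^{-A-F_n}$. So (5) holds for all $n$ once $A$ is fixed large. The radii have three further properties:

- $r_n\ge e^{-Cn}$ everywhere;
- on $\{\ell\ge2h\}$, $r_n$ is independent of $n$ for $n>h^{-2}$;
- on $\{\ell<h/2\}$, $r_n\le e^{-cn}$ and $c\le r_{n+1}/r_n\le1$.

Let $w_n=b/r_n$ be the function of §3.2 for these radii. On $\{\ell\geq 2h\}$ it is eventually independent of $n$. The set $\operatorname{supp}d\chi\cap\{\ell\le2h\}$ is a compact subset of $W$. There the hypothesis on $G$ and interior elliptic estimates bound $|Hw_n|+|\nabla w_n|$ by a fixed power of $1/r_n$. Hence (7) gives
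$$|\mathcal L(\chi w_n)|\le C\big(|H\chi w_n|+r_n|\nabla(\chi w_n)|\big)+e^{C'n}.$$
By Lemma 5, $\|\chi w_n\|\le Ce^{C'n}$. Therefore $\sum_ne^{-2(C'+1)n}|\chi w_n|^2$ is integrable. So there is $m$ such that, for almost every $x$ near $o$,
$$|w_n(x)|\le C_x\,r_n(x)^{-m}\quad\text{for all }n.$$

Fix such an $x$. Let $\Phi(\cdot,y)$ be a fundamental matrix of $Q^t$ with pole $y$ close to $x$. Green's formula, on a fixed ball with a small ball about $x$ removed, gives
$$G(x,y)=\mathcal T\big(\Phi(\cdot,y)\big)(x)+O(1).$$
Choose $n$ with $2r_n(x)\le d(x,y)\le Cr_n(x)$. The trace of $\Phi(\cdot,y)$ on the rescaled sphere has norm $O(1/r_n)$. Thus $|G(x,y)|\le C|w_n(x)|+O(1)=O(d(x,y)^{-m})$. ∎

## 4. Local uniqueness

A *Green kernel* of $L$ means a kernel with $L_xE=-\delta_yI$ and $E(x,y)=E(y,x)^t$. It differs from a parametrix by a smooth kernel. We keep the notation $o,W$ of Section 2.

**Proposition 6.** *(a) Let $L,\tilde L$ be Lamé operators near $o$, with the same $s>0$. Suppose their coefficients agree on $W$, and they have Green kernels $E,\tilde E$ near $o$ that agree on $W\times W$. Then $(\lambda,\mu,\rho)=(\tilde\lambda,\tilde\mu,\tilde\rho)$ near $o$.*

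*(b) The same holds for the coefficients $\gamma>0$ and $q$ of the scalar operators $\operatorname{div}\gamma\nabla-sq$, if the hypothesis holds for two distinct values of $s$.*

### 4.1 Preliminaries

**The augmented system.** Following Weck [We], put $\iota u=(u,\operatorname{div}u)$. Modulo terms of order at most one in $\iota u$,
$$Lu\equiv\mu\Delta u,\qquad\operatorname{div}Lu\equiv(\lambda+2\mu)\Delta\operatorname{div}u+2\nabla\mu\cdot\Delta u.$$
So $Lu=0$ implies $P_L\iota u=0$, where $P_L$ is a $4\times4$ Laplace-type system in the frame $e_j$. In particular $L$ has the UCP.

**Jets of solutions.** Use normal coordinates $z$ at a point $x$.

$(\ast)$ *Every $m$-jet satisfying $Lu=O(|z|^{m-1})$ is the jet of a local solution. The dimension of the space of these jets is independent of $x$.*

Indeed, by ellipticity the frozen principal part $L_0$ maps homogeneous polynomials of degree $j$ onto those of degree $j-2$. So this space has the same dimension as the space of polynomial solutions of $L_0$ of degree at most $m$. Rescale a tiny ball to unit size, and solve the Dirichlet problem for $L$ with a basis of those polynomials as boundary values. The rescaled operator tends to $L_0$, so these solutions have independent $m$-jets. This proves $(\ast)$.

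Consider the solutions with $\iota u=O(|z|^m)$. We claim that the degree-$m$ terms of $\iota u$ fill exactly the space
$$\mathcal G_m=\{(h,k)\text{ homogeneous of degree }m:\ \Delta h=0,\ \operatorname{div}h=0,\ \Delta k=0\}.$$
They lie in $\mathcal G_m$ because $P_L\iota u=0$ and $\operatorname{div}u=O(|z|^m)$. Conversely, $L_0h=0$, so $(\ast)$ realizes $(h,k')$ for some harmonic $k'$. The field $c_1|z|^2\nabla k+c_2kz$ solves $L_0u=0$ and has divergence $k$ if
$$2mc_1+(m+3)c_2=1,\qquad(4m+2)c_1+2c_2=-(\lambda+\mu)/\mu .$$
The determinant is $-(4m^2+10m+6)\neq0$. So $(\ast)$ also realizes $(0,k)$, and the claim follows. In particular, the $m$-jets of the functions $\iota u$, for $u$ a local solution, form a smooth vector bundle.

**Finite type.** The next lemma is classical; compare [Sm].

**Lemma 7.** *Let $\eta$ satisfy $\sum A_je_j\eta=A_0(x)\eta$ on a connected open set, with $A_0$ smooth and $A_1,A_2,A_3$ constant. Suppose $A(\xi)=\sum A_j\xi_j$ is injective for every $\xi\in\mathbb C^3\setminus0$. If $\eta$ vanishes on a nonempty open set, then $\eta=0$.*

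*Proof.* The maximal minors of $A(\xi)$ vanish simultaneously only at 0. By the Nullstellensatz and Cramer's rule, there is $n$ such that $\xi^\gamma I=B_\gamma(\xi)A(\xi)$ for all $|\gamma|=n$, with $B_\gamma$ homogeneous polynomial matrices. So all $n$-th derivatives of $\eta$ are linear combinations of lower ones. The $(n-1)$-jet of $\eta$ then solves a linear ODE along every curve. ∎

### 4.2 Proof of Proposition 6

**Step 1: a differential operator between the solution spaces.** Put $G=E$ for $x\in W$ and $G=\tilde E$ for $y\in W$. Then $\tilde L_xG=L_yG=0$ off the diagonal. So $\iota_x\iota_yG$ satisfies the hypotheses of Theorem C with $P=P_{\tilde L}$, $Q=P_L$ and $m_0=3$.

Denote the $3\times3$ block of the extension again by $G$. The equation $\tilde L_xG=0$ persists by UCP in $y$, and $L_yG=0$ persists by UCP in $x$. For a local solution of $Lu=0$ set
$$\mathcal Tu(x)=-\int G(x,y)L(\chi u)(y)\,dV(y),\qquad\chi=1\text{ near }x .$$
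Then $\tilde L\mathcal Tu=0$, and $\mathcal Tu=u$ on $W$.

Let $x$ be a point where Theorem C(2) holds, and let $u=O(d(x,\cdot)^m)$. A cutoff at scale $\epsilon$ gives $\mathcal Tu(x)=O(\epsilon^{-m}\epsilon^{m-2}\epsilon^3)$. Hence $\mathcal Tu(x)=0$.

By $(\ast)$ we can choose, locally, solutions $u_i$ whose $m$-jets form a frame for the $m$-jets of all solutions. If $j_x^mu=\sum c_i(x)j_x^mu_i$, then $\mathcal Tu(x)=\sum c_i(x)\mathcal Tu_i(x)$ for almost every $x$, and so for every $x$ by continuity. Thus $\mathcal T$ acts on solutions as a differential operator with smooth coefficients.

**Step 2: lowering the order.** Write $V=\iota u$. Suppose $\iota\mathcal Tu-V$ depends only on the $m$-jet of $V$, for some $m\ge1$. Let $\eta(x)\in\operatorname{Hom}(\mathcal G_m,\mathbb R^4)$ be the restriction of this map to $\mathcal G_m$. It is smooth and vanishes on $W$. Extend $\eta$ to all homogeneous polynomials of degree $m$ by a fixed projection onto $\mathcal G_m$. Then
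$$\iota\mathcal Tu-V=\eta(D^mV)+R_{m-1}V .$$
Here $D^mV=(z_je_j)^mV/m!$, regarded as a polynomial in $z$, and $R_{m-1}$ is a differential operator of order $m-1$.

Choose $u$ so that $V$ has leading term $\Phi\in\mathcal G_{m+1}$ at $x$. Apply $P_{\tilde L}$ and evaluate at $x$.

- The left side gives $(P_L-P_{\tilde L})V(x)=0$, since $V$ vanishes to second order.
- The term $R_{m-1}V$ contributes only derivatives of $\Delta\Phi=0$.
- The value $\Delta_gD^mV(x)$ is a linear function of $\Phi$, smooth in $x$. This follows by differentiating $P_LV=0$ $m$ times.

Therefore
$$\sum_j(e_j\eta)(\partial_{z_j}\Phi)=A_0(x,\Phi)\,\eta\qquad\text{for all }\Phi\in\mathcal G_{m+1},$$
with $A_0$ smooth. To apply Lemma 7, we must show that the transpose of $\xi\cdot\partial_z:\mathcal G_{m+1}\to\mathcal G_m$ is injective for complex $\xi\ne0$.

Let $\mathcal A=\mathbb C[\zeta_1,\zeta_2,\zeta_3]/(\zeta\cdot\zeta)$, an integral domain. Under the pairing $(q,\Phi)\mapsto q(\partial)\cdot\Phi$, the complex dual of $\mathcal G_m$ is the degree-$m$ part of $(\mathcal A^3/\mathcal A\zeta)\oplus\mathcal A$. The transpose is multiplication by $\xi\cdot\zeta$, which is injective on $\mathcal A$.

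Suppose $(\xi\cdot\zeta)v=q\zeta$ in $\mathcal A^3$. Then every $\zeta_j$ annihilates $q$ in $\mathcal A/(\xi\cdot\zeta)$. This quotient is a polynomial ring in two variables modulo a nonzero quadratic form, so some linear form is not a zero divisor in it. Hence $q=(\xi\cdot\zeta)q'$ and $v=q'\zeta$. This proves injectivity.

Lemma 7 gives $\eta=0$. By descending induction, $\iota\mathcal Tu(x)$ depends only on $\iota u(x)$.

**Step 3: the operator is scalar.** We now have $\mathcal Tu=Bu+b\operatorname{div}u$ for a matrix field $B$ and a vector field $b$. Moreover, $\operatorname{div}\mathcal Tu(x)=0$ whenever $\iota u(x)=0$. Thus $\operatorname{div}_z(B(x)h+b(x)k)=0$ for all $(h,k)\in\mathcal G_1$. This forces $b=0$, and $\operatorname{tr}(BA)=0$ for all trace-free $A$. So $\mathcal Tu=\alpha u$ for a scalar function $\alpha$. It equals 1 on $W$ and is therefore positive near $o$.

**Step 4: the scalar is 1.** By $(\ast)$ with $m=2$, there is a matrix field $C$ with $\tilde L(\alpha u)=C\,Lu$ for *all* smooth $u$. Apply the principal symbols to vectors perpendicular and parallel to $\xi$. With $\kappa=\tilde\mu/\mu$, this gives $C=\alpha\kappa I$ and $\tilde\lambda=\kappa\lambda$. Put $v=\nabla(\alpha\kappa)$ and $w=\kappa\nabla\alpha$. The identity becomes
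$$\sigma(u)v+\operatorname{div}\big(\lambda(u\cdot w)g+\mu(u\otimes w+w\otimes u)\big)=s\alpha(\tilde\rho-\kappa\rho)u .$$
Its first-order part says that, for every matrix $A=\nabla u$,
$$\mu A(v+w)+A^t(\mu v+\lambda w)+(\operatorname{tr}A)(\lambda v+\mu w)=0 .$$
Taking $A$ antisymmetric, and then symmetric and trace-free, gives $v=-w$ and $\lambda w=\mu w=:Y$. The zeroth-order part then reads
$$2\varepsilon(Y)+(\operatorname{div}Y)g=s\alpha(\tilde\rho-\kappa\rho)g.$$
So the trace-free part of $\varepsilon(Y)$ vanishes. Lemma 7 applies to this equation: for nonzero complex $\xi,Y$, the matrix $\xi\otimes Y+Y\otimes\xi$ has rank 1 or 2 and is not a multiple of the identity. Since $Y=0$ on $W$, we get $Y=0$. Hence $\alpha=\kappa=1$ and $\tilde\rho=\rho$. This proves (a).

**The scalar case.** Steps 1 and 2 apply with $\iota u=u$ and with $\mathcal G_m$ the homogeneous harmonic polynomials. They give $\mathcal Tu=\alpha u$ for each of the two values of $s$. Comparing coefficients as in Step 4 gives
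$$\alpha^2\tilde\gamma=\gamma,\qquad\operatorname{div}(\tilde\gamma\nabla\alpha)=s(\alpha\tilde q-q/\alpha).$$
By the first equation, $\alpha$ does not depend on $s$. So both sides of the second equation vanish. By UCP, $\alpha=1$, and (b) follows. ∎

## 5. Proof of Theorem B

With a body force $F$, so that $Lu=-F$, the weak form of (2) is
$$\int_{\Omega_+}\big(\sigma(u):\varepsilon(v)+s\rho\,u\cdot v\big)+\int_\Gamma p\,v\cdot\nu=\int_{\Omega_+}F\cdot v+\int_{\partial M}f\cdot v,$$
$$\int_{\Omega_-}\big((s\rho_-)^{-1}\nabla p\cdot\nabla q+\lambda_-^{-1}pq\big)-\int_\Gamma q\,u\cdot\nu=0 .$$
The sum of the left sides is coercive on $H^1\times H^1$ by Korn's inequality. Their difference is symmetric. So the problem is uniquely solvable, $\mathcal N_s$ is symmetric, and for $f=0$ the map $F\mapsto u$ is given by a Green kernel. For smooth data, Neumann regularity applied alternately to $u$ and $p$ gives smoothness up to the boundaries.

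**Lemma 8.** *If $\mathcal N_s=\widetilde{\mathcal N}_s$, then $\lambda,\mu,\rho$ and $\tilde\lambda,\tilde\mu,\tilde\rho$ agree to infinite order on $\Sigma$. The same holds for positive $\gamma,q$ if the local Neumann-to-Dirichlet maps of $\operatorname{div}\gamma\nabla-sq$ agree for two values $s>0$.*

*Proof.* This is the usual boundary-layer argument; compare [DDDZ]. In boundary normal coordinates take $f=e^{ix'\cdot\xi/h}f_0(x')$, with $\xi\ne0$ and $f_0$ of small support. As $h\to0$, the solution has an expansion to all orders in $H^1$,
$$u\sim he^{ix'\cdot\xi/h}\sum_{j\ge0}h^jU_j(x',x_3/h),$$
with exponentially decaying profiles. Indeed, the $U_j$ solve, recursively, the uniquely solvable half-space traction problem for the frozen principal part, and coercivity bounds the remainder. The leading profile has traction $f_0(x')$.

Let $\theta$ be a cutoff in the chart, equal to 1 near $\operatorname{supp}f_0$. Test the equation for $u$ against $\theta\bar{\tilde u}$, and the equation for $\bar{\tilde u}$ against $\theta u$. The boundary terms agree, by equality and symmetry of the two maps. Writing $\delta\lambda=\lambda-\tilde\lambda$ and so on, we get
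$$\int\theta\big(\delta\lambda\operatorname{div}u\operatorname{div}\bar{\tilde u}+2\delta\mu\,\varepsilon(u):\varepsilon(\bar{\tilde u})+s\,\delta\rho\,u\cdot\bar{\tilde u}\big)=O(h^\infty).$$

Argue by induction on $k\ge0$. Suppose that $\delta\lambda=ax_3^k+O(x_3^{k+1})$ and $\delta\mu=bx_3^k+O(x_3^{k+1})$. If $k\ge2$, suppose also that $\delta\rho=cx_3^{k-2}+O(x_3^{k-1})$. For $k<2$ omit the terms with $c$ below. Divide by $h^{k+1}$, let $h\to0$, and localize $f_0$. At each point of $\Sigma$ we obtain
$$\int_0^\infty\Big(t^k\big(a\operatorname{div}U\operatorname{div}\bar{\tilde U}+2b\,\varepsilon(U):\varepsilon(\bar{\tilde U})\big)+sc\,t^{k-2}U\cdot\bar{\tilde U}\Big)dt=0 .\tag{9}$$
Here $U,\tilde U$ are the decaying frozen half-space solutions with tangential frequency $\xi$ and a common, arbitrary traction.

Normalize $|\xi|=1$ at the point. Put $\zeta=(i\xi,-1)$ and $I_k=\int_0^\infty t^ke^{-2t}dt$. The divergence-free solutions are $U=ve^{\zeta\cdot x}$ with $v\cdot\zeta=0$, and for them $\tilde U=(\mu/\tilde\mu)U$. Take first $v$ tangential and perpendicular to $\xi$, and then $v=\zeta$. This gives
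$$2bI_k+scI_{k-2}=0,\qquad4bI_k+scI_{k-2}=0,$$
so $b=c=0$.

The tractions of the divergence-free solutions span the same plane for both media. For a traction outside this plane, $\operatorname{div}U$ and $\operatorname{div}\tilde U$ are nonzero and harmonic, hence nonzero multiples of $e^{\zeta\cdot x}$. So (9) gives $a=0$, which completes the induction.

In the scalar case the same argument gives $2bI_k+scI_{k-2}=0$, where $b,c$ are the corresponding coefficients of $\delta\gamma,\delta q$. Two values of $s$ give $b=c=0$. ∎

**A common cap.** Enlarge $M$ by pushing its boundary outward over a small disc compactly contained in $\Sigma$. Call the added open set $B$, and from now on include it in both solids. Extend $g$. By Lemma 8, the two media have smooth admissible extensions that agree on $B$. Let $E,\tilde E$ be the Green kernels of the enlarged media.

Let $(u,p)$ be the solution for a force $F\in C_c^\infty(B)$. Its traction on the old boundary lies in $C_c^\infty(\Sigma)$. Inside $M$, replace $(u,p)$ by the solution of the second medium with this traction. The displacement on $\Sigma$ is unchanged, so the glued field solves the second enlarged problem. Hence $E=\tilde E$ on $B\times B$.

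**Propagation.** Let $O$ be the component of $\Omega_+\cap\widetilde\Omega_+$ containing $B$. Let $O_1\subset O$ be the largest connected open set containing $B$ on which the solid coefficients agree. By UCP in each variable, $E=\tilde E$ on $O_1\times O_1$.

If $O_1\ne O$, some coordinate ball in $O_1$ has a boundary point $o\in O\setminus O_1$. Apply Proposition 6(a), with $W$ the part of this ball near $o$. The coefficients then agree near $o$, contradicting maximality. Thus $O_1=O$.

**The interface.** Suppose $O\ne\widetilde\Omega_+$. Since $\widetilde\Omega_+$ is connected, there is $x_0\in\partial O\cap\widetilde\Omega_+$. Then $x_0\in\Gamma$, and the solid side of $\Gamma$ near $x_0$ lies in $O$. Let $e\ne0$ be tangent to $\Gamma$ at $x_0$. The tangential traction of $E(\cdot,y)$ vanishes on $\Gamma$. Therefore
$$\varepsilon_x\big(\tilde E(x,y)\big)(e,\nu)\big|_{x=x_0}=0\qquad\text{for }y\in O .$$
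By UCP in $y$, this holds on $\widetilde\Omega_+\setminus\{x_0\}$.

Every solution of $\tilde Lv=0$ near $x_0$ satisfies $v(x)=-\int\tilde E(x,y)\tilde L(\chi v)(y)\,dV(y)$ there, where $\chi=1$ near $x_0$. Hence $\varepsilon(v)(e,\nu)=0$ at $x_0$ for all such $v$. But by $(\ast)$ their 1-jets are arbitrary, a contradiction. So $O=\widetilde\Omega_+$, and by symmetry $O=\Omega_+$. This proves the first assertion of Theorem B.

**The fluid.** Now $E=\tilde E$ on $\Omega_+\times\Omega_+$. So every force $F\in L^2(\Omega_+)$ produces the same solid displacement in both media.

Let $p\in C^\infty(\overline{\Omega_-})$ be any solution of the first fluid equation. Choose a smooth $u$, supported near $\Gamma$, satisfying both transmission conditions in (2). This is possible because $\nabla_\nu u$ enters the traction through an invertible matrix. Then $(u,p)$ is the solution for $F=-Lu$. The second medium has a solution $(u,\tilde p)$ with the same $u$. The transmission conditions give
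$$\tilde p=p,\qquad\tilde\rho_-^{-1}\partial_\nu\tilde p=\rho_-^{-1}\partial_\nu p\qquad\text{on }\Gamma .$$
So on each component of $\Omega_-$, the Neumann-to-Dirichlet maps of $\operatorname{div}\gamma\nabla-sq$, with $\gamma=1/\rho_-$ and $q=1/\lambda_-$, agree for both values of $s$. Repeat the cap and propagation steps on that component, using the scalar parts of Lemma 8 and Proposition 6. This gives $\rho_-=\tilde\rho_-$ and $\lambda_-=\tilde\lambda_-$. ∎

## 6. Proof of Theorem A

Let $\mathcal H=L^2(\Omega_+,\rho)\oplus L^2(\Omega_-,\rho_-)$, a space of vector fields. As in [ES, §3], let $A\ge0$ be the self-adjoint operator of the closed form
$$\int_{\Omega_+}\sigma(u):\varepsilon(u)+\int_{\Omega_-}\lambda_-|\operatorname{div}u^-|^2 .$$
Its form domain consists of the pairs with $u\in H^1$, $\operatorname{div}u^-\in L^2$ and matching normal traces on $\Gamma$. The solution $\mathbf u^f=(u,u^-)$ of (1) is smooth in time with values in this domain, and it grows at most polynomially. Its Laplace transform solves (2).

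By Theorem B, it suffices to show that the two responses agree *for all time* for the sources $f=\beta(t)f_0(x)$, with one fixed nonzero $\beta\ge0$. For $T=\infty$ this is the hypothesis. For finite $T$ we use the continuation argument of the boundary control method; compare [BL, DDDZ].

We need the theorem of Tataru [Ta], in the version for systems of Eller, Isakov, Nakamura and Tataru [EINT]. It gives unique continuation across noncharacteristic surfaces for wave equations with smooth time-independent coefficients, coupled through first-order terms. The Lamé system has this form in the unknowns $(u,\operatorname{div}u,\operatorname{curl}u)$. In global form: on a compact connected domain, a solution with zero Cauchy data on a boundary patch for $t\in(a,b)$ vanishes everywhere for $t\in(a+T',b-T')$, where $T'<\infty$ depends only on the domain, the patch and the coefficients.

Apply this first in the solid. Then apply it to the pressure, whose Cauchy data on $\Gamma$ vanish when $u$ does. We obtain $T_1<\infty$, valid for both media, with the following property. If a smooth solution of the equations (1) with $f=0$ and arbitrary initial data has $u=0$ on $\Sigma$ during a time interval of length at least $T_1-1$, then $u=0$ and $p=0$ everywhere during some open time interval. At such times $\mathbf u,\partial_t\mathbf u\in\ker A$. So the solution is affine in $t$, and its solid part vanishes for all time.

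Put $\mathcal F=C_c^\infty(\Sigma\times(0,T_1))$, $T_0=T_1+1$ and $T_*=2T_0+2$. Let $\mathcal H_0$ be the closed span of all states $\mathbf u^f(t)$, with $f\in C_c^\infty(\Sigma\times(0,\infty))$ and $t\ge0$.

*The states $\mathbf u^f(T_0)$, $f\in\mathcal F$, are dense in $\mathcal H_0$.* Let $\varphi$ be orthogonal to them, and put $\mathbf w(t)=A^{-1/2}\sin(t\sqrt A)\varphi$, with solid part $w$. By Duhamel's formula,
$$(\mathbf u^f(t),\varphi)=\int_0^t\!\!\int_\Sigma f(t')\cdot w(t-t')\,dS\,dt' .$$
So $w=0$ on $\Sigma\times(1,T_0)$. Applying the property above to time mollifications of $\mathbf w$ gives $w\equiv0$. Hence $\varphi\perp\mathcal H_0$.

Next, $I(t,t')=(\mathbf u^f(t),\mathbf u^h(t'))$ vanishes near both axes and satisfies Blagoveshchenskii's identity
$$(\partial_t^2-\partial_{t'}^2)I=\int_\Sigma\big(f(t)\cdot u^h(t')-u^f(t)\cdot h(t')\big)\,dS.\tag{10}$$
So the data determine $I$ for $t+t'\le T_*$. By density, there is a unitary map $\mathcal U:\mathcal H_0\to\widetilde{\mathcal H}_0$ with $\mathcal U\mathbf u^f(t)=\tilde{\mathbf u}^f(t)$ for $t\le T_0+1$.

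For $f\in\mathcal F$ and $t\ge T_0$, the source vanishes on $[t-1,t+1]$. Hence
$$\mathbf u^f(t+1)+\mathbf u^f(t-1)=2\cos(\sqrt A)\,\mathbf u^f(t).$$
Taking $t=T_0$ and using density shows that $\cos\sqrt A$ preserves $\mathcal H_0$ and that $\mathcal U\cos\sqrt A=\cos(\sqrt{\tilde A})\,\mathcal U$ there. The same recursion then gives $\mathcal U\mathbf u^f(t)=\tilde{\mathbf u}^f(t)$ for all $t$.

Thus $I=\tilde I$ at all times, for $f,h\in\mathcal F$. For $t\geq T_1$ we have $f(t)=0$, so (10) gives $u^f(t)=\tilde u^f(t)$ on $\Sigma$. For $t<T_1$ this equality is part of the hypothesis. Taking Laplace transforms gives $\mathcal N_s=\widetilde{\mathcal N}_s$ for every $s>0$, and Theorem B completes the proof. ∎

## References

- [BL] M. Belishev, I. Lasiecka, The dynamical Lamé system: regularity of solutions, boundary controllability and boundary data continuation, *ESAIM Control Optim. Calc. Var.* 8 (2002).
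- [CJLT] L. Chen, Y. Jiang, H. Liu, L. Tao, Determining Schrödinger potentials on Riemannian manifolds, arXiv:2609.18711.
- [DD] H. Diao, U. Durdiev, Unique determination of the Lamé parameters in three dimensions, arXiv:2610.14741.
- [DDDZ] H. Diao, Y. Dong, U. Durdiev, W. Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.
- [EINT] M. Eller, V. Isakov, G. Nakamura, D. Tataru, Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems, *Collège de France Seminar* XIV, North-Holland, 2002.
- [ES] N. Eptaminitakis, P. Stefanov, The solid-fluid transmission problem, arXiv:2111.03218.
- [H] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, 1985.
- [O1] OpenAI, Global uniqueness for the smooth isotropic elasticity inverse problem, preprint, 2026, github.com/openai/math.
- [O2] OpenAI, Smooth anisotropic uniqueness in the Calderón problem from one boundary patch, preprint, 2026, github.com/openai/math.
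- [PSU] G. Paternain, M. Salo, G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, *Math. Ann.* 363 (2015).
- [Sm] K. T. Smith, Formulas to represent functions by their derivatives, *Math. Ann.* 188 (1970).
- [SUV] P. Stefanov, G. Uhlmann, A. Vasy, The transmission problem in linear isotropic elasticity, arXiv:1904.03842.
- [Ta] D. Tataru, Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem, *Comm. Partial Differential Equations* 20 (1995).
- [Tay] M. Taylor, *Partial Differential Equations II*, Springer, 1996.
- [We] N. Weck, Außenraumaufgaben in der Theorie stationärer Schwingungen inhomogener elastischer Körper, *Math. Z.* 111 (1969).
- [Z] J. Zhai, Determination of the density in the linear elastic wave equation, arXiv:2503.12825.
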